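# Recoupling conditioned walks, and testing correlations with limited communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ and $Q$ be positive distributions on a finite set $\mathcal X\times\mathcal Y$. Alice and Bob hold the two halves of $n$ independent samples from one of them. Alice sends a message of rate $R$, and Bob must name the source. Ahlswede and Csiszár asked in 1986 for the optimal error exponent $\theta(R)$. We prove that
$$\theta(R)\le\sup\{\mathsf{Han}(U)\mid U-X-Y,\ I(U;X\,|\,Y)\le R\},$$
where $\mathsf{Han}(U)$ is the quantity appearing in Han's lower bound. The proof resembles Sağlam's method of altering a conditioned random walk without disturbing its marginals.

From this inequality and two complementary ones we determine $\theta(R)$, at every rate, for every pair of doubly symmetric binary sources. A second-order version gives, for every positive finite source, a single-letter formula for the largest Fisher information Bob can obtain at rate $R$, with or without interaction. It also shows that $k$ bits of interaction yield Fisher information at most $2k\ln 2/(1-\rho^2)^2$ about a binary correlation $\rho$, and that this constant is sharp.

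## 1 Introduction

Suppose that pairs $(X_1,Y_1),\ldots,(X_n,Y_n)$ are drawn independently, either all from $P$ or all from $Q$. Alice sees $\mathbf X=(X_1,\ldots,X_n)$ and sends a function $M$ of it taking at most $e^{nR}$ values, where $R>0$. Bob sees $M$ and $\mathbf Y=(Y_1,\ldots,Y_n)$, and under $P$ he must accept with probability $1-o(1)$. We wish to find $\theta(R)$, the supremum of the $\theta$ for which his acceptance probability under $Q$ can be made $e^{-n\theta+o(n)}$.

Ahlswede and Csiszár [AC86] expressed $\theta(R)$ as a limit over all block lengths, and evaluated it when $Q$ is the product of the marginals of $P$. Evaluating it in general is a long-standing problem of network information theory. Its standard test case is the *doubly symmetric binary source*,
$$P(x,y)=\frac{1+\rho xy}{4},\qquad Q(x,y)=\frac{1+\sigma xy}{4},\qquad x,y\in\{-1,1\},\tag{1}$$
in which the players must tell correlation $\rho$ from correlation $\sigma$. We settle this case for all $\rho,\sigma\in(-1,1)$. We also settle the corresponding local estimation problem for arbitrary positive finite sources.

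### 1.1 Motivating our bounds on $\theta(R)$

A natural strategy for Alice is to describe a noisy copy $U_i$ of each $X_i$. She checks the empirical distribution of the pairs $(U_i,X_i)$, and Bob checks that of the pairs $(U_i,Y_i)$. Let $P_{UXY}$ and $Q_{UXY}$ be obtained from $P$ and $Q$ by attaching $U$ through the same channel. Under $Q$, the probability that both checks pass has exponent
$$\mathsf{Han}(U):=\min\bigl\{D(\tilde P\,\|\,Q_{UXY})\bigm|\tilde P_{UX}=P_{UX},\ \tilde P_{UY}=P_{UY}\bigr\}.\tag{2}$$
Describing $U$ takes rate $I(U;X)$. Hashing the description lowers the rate towards $I(U;X|Y)$, but collisions may then mislead Bob. Here and below, entropies and mutual informations are computed under $P$.

**Theorem 1.1** (Han [Han87]; Shimokawa, Han and Amari [SHA94]). *Let $U-X-Y$ be a Markov chain. If $I(U;X)\le R$ then $\theta(R)\ge\mathsf{Han}(U)$. In every case $\theta(R)\ge\min\{\mathsf{Han}(U),\,R-I(U;X|Y)\}$.*

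An arbitrary encoder need not resemble this strategy. Our first theorem says that (2) limits it nevertheless, even if the players interact. Protocols and their information cost $\mathsf{IC}$ are defined in Section 2.

**Theorem 1.2.** *Let $\Pi$ be the transcript of an $r$-message protocol on $n$ samples. There is an $r$-message protocol on one sample whose transcript $U$ satisfies*
$$\mathsf{IC}(\Pi)=n\,\mathsf{IC}(U)\qquad\text{and}\qquad D(P_{\Pi\mathbf Y}\,\|\,Q_{\Pi\mathbf Y})\le n\,\mathsf{Han}(U).$$
*In particular, $\theta(R)\le\sup\{\mathsf{Han}(U)\mid U-X-Y,\ I(U;X|Y)\le R\}$.*

Our formulation in terms of conditioned walks follows Sağlam's proof that $\langle v,S^{t+2}u\rangle\ge\langle v,S^tu\rangle^{1+2/t}$ for nonnegative symmetric $S$ and nonnegative unit vectors $u,v$ [Sağ18]. He conditions a walk at its two ends and replaces one step by three: forward, backward and forward again. The replacement has the same initial and final distributions as the old step, so the new walk still meets the conditions at its ends. He then computes its divergence from a different reference walk one step at a time.

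We work with the walk that turns $\mathbf X$ into $\mathbf Y$ coordinate by coordinate, conditioned on the transcript. Any coupling of a step's two marginals can serve as its replacement, and all steps can be replaced at once. Choosing the coupling that is cheapest under $Q$ is exactly the minimization in (2).

Theorem 1.2 does not charge for hash collisions. For the following class of sources we can supply that charge as well.

**Theorem 1.3.** *Let $(X,Y)\sim P$, let $V$ be obtained from $Y$ through any finite channel, and let $Y'$ be a fresh sample from the law of $Y$ given $V$. If $Q$ is the law of $(X,Y')$, then*
$$\theta(R)=\sup_{U-X-Y}\min\{\mathsf{Han}(U),\ R-I(U;X|Y)\}.$$

Constant $V$ gives testing against independence.

For the sources (1) we may assume $\rho\ge0$, by negating $Y$ if necessary. For $m\in[-1,1]$ put
$$\varphi(m):=\tfrac{1+m}2\log(1+m)+\tfrac{1-m}2\log(1-m),\qquad e(m):=\max_{\lambda\in\mathbb R}G(m,\rho m,\lambda),$$
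where
$$G(a,b,\lambda):=\lambda b-\tfrac{1+a}{2}\log(\cosh\lambda+\sigma\sinh\lambda)-\tfrac{1-a}{2}\log(\cosh\lambda-\sigma\sinh\lambda).$$
The following is our main result.

**Theorem 1.4.** *Let $0\le\rho<1$ and $-1<\sigma<1$ with $\sigma\ne\rho$, and define*
$$c(m):=\begin{cases}\varphi(m)&\text{if }\sigma<0,\\ \varphi(m)-\varphi(\rho m)+e(m)&\text{if }0\le\sigma<\rho,\\ \varphi(m)-\varphi(\rho m)&\text{if }\sigma>\rho.\end{cases}$$
*For the sources (1) and every $R>0$,*
$$\theta(R)=\max\{\mathbb E\,e(A)\mid \mathbb E\,c(A)\le R\},\tag{3}$$
*where $A$ ranges over random variables in $[0,1]$. It suffices to let $A$ take two values.*

Thus hashing is useless when the correlations have opposite signs. When the alternative is the more strongly correlated source, hashing costs nothing in the exponent. In between, each unit of exponent requires one extra unit of rate. The theorem also gives the least rate at which Bob does as well as if he saw $\mathbf X$.

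| Alternative | Least $R$ with $\theta(R)=D(P\Vert Q)$ |
|---|---|
| $\sigma<0$ | $H(X)$ |
| $0\le\sigma<\rho$ | $H(X\mid Y)+D(P\Vert Q)$ |
| $\sigma>\rho$ | $H(X\mid Y)$ |

### 1.2 Related work on $\theta(R)$

Ahlswede and Csiszár also proved that, for positive $Q$, allowing Bob any fixed error probability below 1 under $P$ leaves the exponent unchanged. Our results therefore hold in that formulation too. The zero-rate problem was solved in [Han87, SP92].

Rahman and Wagner [RW12] solved testing against conditional independence. They also derived an upper bound for other sources, by giving Bob extra information that reduces the problem to that case. Further upper bounds are due to Hadar, Liu, Polyanskiy and Shayevitz [HLPS19b], Kochman [Koc24], and Wen and Gohari [WG24]. The scheme of [SHA94] is known to be suboptimal for some sources [Wat22, KW23]. Binary sources are studied in particular in [HK18, Wat22].

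To our knowledge, no earlier work determines the function $\theta$ for (1) when $\rho\sigma\neq0$. The case $\sigma=0$ is due to [AC86]. We recall that the case of a product null, which includes $\rho=0$, has been treated recently by Wu and Watanabe. We claim no novelty for these two cases.

### 1.3 Our results in estimation

Let $P_t$ be a family of distributions, differentiable at $t=t_0$, with $P_{t_0}=P$ positive. Let $s=\partial_t\log P_t|_{t=t_0}$ be its score. How much Fisher information about $t$ can Bob obtain at rate $R$?

This question goes back to Berger [Ber79]. Zhang and Berger [ZB88] and Han and Amari [HA95] constructed estimators, Amari [Ama89] solved the zero-rate case, and Ahlswede and Burnashev [AB90] gave a characterization as a limit over block lengths. See [HA98] for a survey. Amari [Ama11] describes even the binary case as a long-standing problem.

Let $F_r(n,R)$ be the supremum of the Fisher information of $(\Pi,\mathbf Y)$ at $t_0$ over $r$-message protocols with at most $e^{nR}$ transcripts. The problem is local: the protocol may depend on $t_0$. For a protocol $U$ on one sample, define
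$$\mathsf{Fi}(U):=\mathbb E\,s^2-\min_{a,b}\mathbb E\bigl(s(X,Y)-a(U,X)-b(U,Y)\bigr)^2.\tag{4}$$

**Theorem 1.5.** *For all $r\ge1$ and $R>0$,*
$$\lim_{n\to\infty}\tfrac1nF_r(n,R)=\sup\{\mathsf{Fi}(U)\mid U\text{ has }r\text{ messages},\ \mathsf{IC}(U)\le R\}.$$
*When $r=1$ it suffices to let $U$ take $|\mathcal X|+1$ values.*

The lower bound is in essence the scheme of Han and Amari. Our contribution is the matching upper bound.

**Theorem 1.6.** *Let the parameter be the correlation $\rho\in(-1,1)$ in (1).*

1. *For $r=1$, the limit in Theorem 1.5 is $m^2/(1-\rho^2)$, where $m\in[0,1]$ is the largest number with $\varphi(m)-\varphi(\rho m)\le R$.*
2. *For any number of samples and messages, the Fisher information of $(\Pi,\mathbf Y)$ is at most $2\,\mathsf{IC}(\Pi)/(1-\rho^2)^2$. The constant is best possible.*

Hadar, Liu, Polyanskiy and Shayevitz [HLPS19a] studied the local minimax squared error of estimating $\rho$ with $k$ bits of interaction. They placed it asymptotically between $(1-|\rho|)^2$ and $(1-\rho^2)^2$, in units of $1/(2k\ln2)$. Part 2 raises their lower bound to $(1-\rho^2)^2$ for binary sources.

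## 2 Preliminaries

Logarithms are natural. The distributions $P$ and $Q$ are positive everywhere. A subscript denotes the law of the indicated variables under that source.

An additive $o(n)$ in the length of a message is immaterial, since the players can use only the first $(1-\eta)n$ samples and let $\eta\to0$.

### 2.1 Information theory

We use the chain rule and the data processing inequality freely. Suppose a test rejects with probability $\alpha$ under $P$ and accepts with probability $\beta$ under $Q$. Data processing gives
$$D(P_{M\mathbf Y}\|Q_{M\mathbf Y})\ge(1-\alpha)\log(1/\beta)-\log2.\tag{5}$$
Hence a bound on $\frac1nD(P_{M\mathbf Y}\|Q_{M\mathbf Y})$ that holds for all encoders of rate $R$ is a bound on $\theta(R)$.

### 2.2 Protocols

In an *$r$-message protocol* the players speak alternately, with Alice last. They may use private randomness, and their messages come from finite sets. The transcript $\Pi$ has the usual rectangle property
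$$\Pr[\Pi=\pi\mid\mathbf x,\mathbf y]=f_\pi(\mathbf x)\,g_\pi(\mathbf y).\tag{6}$$
Its *information cost* is
$$\mathsf{IC}(\Pi):=I(\Pi;\mathbf X|\mathbf Y)+I(\Pi;\mathbf Y|\mathbf X).$$
By the chain rule this is a sum with one term per message. That term is the mutual information between the message and the speaker's input, given the listener's input and the earlier messages. In particular $\mathsf{IC}(\Pi)\le H(\Pi)$.

We write $U$ for the transcript of a protocol on one sample, and define $\mathsf{Han}(U)$ by (2). For $r=1$, such a protocol is just a Markov chain $U-X-Y$, and
$$\mathsf{IC}(U)=I(U;X|Y)=I(U;X)-I(U;Y).$$

## 3 A single-letter bound on $D(P_{\Pi\mathbf Y}\|Q_{\Pi\mathbf Y})$

In this section we prove Theorem 1.2. Fix the protocol. Probabilities refer to the source $P$ unless stated otherwise.

### 3.1 The reference walk

For $0\le i\le n$ let
$$Z_i:=(Y_1,\ldots,Y_i,X_{i+1},\ldots,X_n).$$
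This is a Markov chain from $Z_0=\mathbf X$ to $Z_n=\mathbf Y$. Its $i$th step passes coordinate $i$ through the channel $P(y|x)$ and leaves $W_i:=(Y_{<i},X_{>i})$ unchanged.

### 3.2 Walks conditioned on a transcript

**Lemma 3.1.** *Conditioned on $\Pi=\pi$, the sequence $Z_0,\ldots,Z_n$ is a Markov chain.*

*Proof.* By (6), conditioning multiplies the probability of a path by $f_\pi(z_0)g_\pi(z_n)$ and a constant. The result is still a product of functions of consecutive pairs $(z_{i-1},z_i)$. ∎

Put $U_i:=(\Pi,W_i)$. Then $(U_i,X_i)$ carries the same data as $(\Pi,Z_{i-1})$, and $(U_i,Y_i)$ the same data as $(\Pi,Z_i)$. Let $J$ be independent and uniform on $\{1,\ldots,n\}$, and put $U:=(J,U_J)$.

The next lemma is the standard direct sum argument [Kas85, BR14], written in terms of the walk.

**Lemma 3.2.** *$U$ is the transcript of an $r$-message protocol with input $(X_J,Y_J)$, and $\mathsf{IC}(\Pi)=n\,\mathsf{IC}(U)$.*

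*Proof.* The first speaker samples $J$ and $W_J$ and attaches them to the first message. The players put their inputs in coordinate $J$. Alice privately samples $X_{<J}$ given $Y_{<J}$, and Bob privately samples $Y_{>J}$ given $X_{>J}$, both according to $P$. They then run the given protocol.

Both the reference walk and the conditioned walk are Markov. Therefore
$$I(\Pi;\mathbf Y|\mathbf X)=\sum_i\bigl(H(Z_i|Z_{i-1})-H(Z_i|Z_{i-1},\Pi)\bigr)=\sum_iI(\Pi;Y_i|X_i,W_i).$$
Since $W_i$ is independent of $(X_i,Y_i)$, the $i$th term equals $I(U_i;Y_i|X_i)$. Reading the walks backwards gives $I(\Pi;\mathbf X|\mathbf Y)=\sum_iI(U_i;X_i|Y_i)$. Adding the two identities proves the claim. ∎

### 3.3 Recoupled walks

**Lemma 3.3.** *For $1\le i\le n$, let $w_i\ge0$ be a function of $(\Pi,Z_{i-1},Z_i)$ such that*
$$\mathbb E[w_i\mid\Pi,Z_{i-1}]=\mathbb E[w_i\mid\Pi,Z_i]=1.$$
*Then $\tilde P:=w_1\cdots w_n\,P_{\Pi\mathbf X\mathbf Y}$ is a probability distribution. Under $\tilde P$, the law of $(\Pi,Z_{i-1},Z_i)$ is its original law multiplied by $w_i$, and the law of $(\Pi,\mathbf Y)$ is unchanged.*

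*Proof.* Let $\psi$ be a function of $(\Pi,Z_{i-1},Z_i)$, and consider $\mathbb E[\psi\,w_1\cdots w_n]$. By Lemma 3.1,
$$\mathbb E[w_j\mid\Pi,Z_0,\ldots,Z_{j-1}]=1\qquad\text{and}\qquad\mathbb E[w_j\mid\Pi,Z_j,\ldots,Z_n]=1.$$
The first identity removes the factors $w_n,\ldots,w_{i+1}$, in that order. The second then removes $w_1,\ldots,w_{i-1}$. What remains is $\mathbb E[\psi w_i]$, which proves the claim about step $i$.

Taking $\psi=1$ shows that $\tilde P$ has total mass 1. Taking $i=n$ and $\psi$ a function of $(\Pi,Z_n)$ gives the last claim. ∎

### 3.4 Adding up the steps

*Proof of Theorem 1.2.* Let $P_i$ be the law of $(U_i,X_i,Y_i)$, and set
$$Q_i(u,x,y):=P_i(u,x,y)\frac{Q(x,y)}{P(x,y)}.$$
This is the law produced by the protocol of Lemma 3.2 when $J=i$ and its input is drawn from $Q$.

Let $\tilde P_i$ minimize $D(\tilde P_i\|Q_i)$ among laws with the same $(u,x)$ and $(u,y)$ marginals as $P_i$. The minimization (2) separates over the values of $J$, so
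$$\sum_iD(\tilde P_i\|Q_i)=n\,\mathsf{Han}(U).$$
Each minimum is finite, because $P_i$ is feasible. Hence $\tilde P_i$ is supported inside the support of $Q_i$, which is that of $P_i$.

The marginal constraints say exactly that $w_i:=\tilde P_i/P_i$ satisfies the hypothesis of Lemma 3.3. Let $\tilde P$ be the resulting law. The protocol is the same under both sources, so
$$Q_{\Pi\mathbf X\mathbf Y}=P_{\Pi\mathbf X\mathbf Y}\prod_i\frac{Q(x_i,y_i)}{P(x_i,y_i)}.$$
Data processing and Lemma 3.3 now give
$$\begin{aligned}D(P_{\Pi\mathbf Y}\|Q_{\Pi\mathbf Y})&\le D(\tilde P\|Q_{\Pi\mathbf X\mathbf Y})\\&=\sum_i\mathbb E_{\tilde P}\log\frac{w_i\,P(X_i,Y_i)}{Q(X_i,Y_i)}\\&=\sum_iD(\tilde P_i\|Q_i)=n\,\mathsf{Han}(U).\end{aligned}$$
The bound on $\theta(R)$ follows from (5), since $\mathsf{IC}(M)\le H(M)\le nR$. ∎

### 3.5 The charge for collisions

**Lemma 3.4.** *Under the hypothesis of Theorem 1.3, every function $M$ of $\mathbf X$ satisfies*
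$$D(P_{M\mathbf Y}\|Q_{M\mathbf Y})+\mathsf{IC}(M)\le H(M).$$

*Proof.* Generate $\mathbf V$ and $\mathbf Y'$ coordinatewise, and let $K(\mathbf v|\mathbf y)$ be the channel from $\mathbf Y$ to $\mathbf V$. The pair $(\mathbf V,\mathbf Y')$ has the law of $(\mathbf V,\mathbf Y)$, and $M-\mathbf V-\mathbf Y'$ is a Markov chain. So for each value $\mu$ of $M$,
$$Q(\mu|\mathbf y)=\sum_{\mathbf v}K(\mathbf v|\mathbf y)\Pr[M=\mu\mid\mathbf V=\mathbf v].$$
Concavity of the logarithm gives
$$\mathbb E_P\log Q(M|\mathbf Y)\ge-H(M|\mathbf V)\ge-H(M).$$
Since $\mathbf Y$ has the same law under both sources, the divergence equals $-H(M|\mathbf Y)-\mathbb E_P\log Q(M|\mathbf Y)$. Finally, $\mathsf{IC}(M)=H(M|\mathbf Y)$. ∎

*Proof of Theorem 1.3.* The lower bound is Theorem 1.1. For the upper bound, take any encoder $M$ of rate $R$ and let $U$ be given by Theorem 1.2. Then $\frac1nD(P_{M\mathbf Y}\|Q_{M\mathbf Y})$ is at most $\mathsf{Han}(U)$. By Lemma 3.4 it is also at most $R-\mathsf{IC}(U)$. Now apply (5). ∎

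## 4 The exponent of doubly symmetric binary sources

In this section we prove Theorem 1.4. Write $\theta^*(R)$ for the right-hand side of (3).

### 4.1 The function $e$

For $a\in[-1,1]$, let $p_a$ be the law on $\{-1,1\}$ with mean $a$. For $|b|<1$, let $e(a,b)$ be the minimum of
$$\sum_xp_a(x)\,D\bigl(K(\cdot|x)\,\|\,Q(\cdot|x)\bigr)\tag{7}$$
over channels $K$ whose output has mean $b$ when the input has law $p_a$.

**Lemma 4.1.** *We have $e(a,b)=\max_\lambda G(a,b,\lambda)$, and the maximum is attained at a $\lambda$ with the sign of $b-\sigma a$. In particular $e(m)=e(m,\rho m)$.*

*Proof.* Let $Q_\lambda(y|x)$ be proportional to $Q(y|x)e^{\lambda y}$. For feasible $K$, the quantity (7) equals
$$G(a,b,\lambda)+\sum_xp_a(x)\,D\bigl(K(\cdot|x)\|Q_\lambda(\cdot|x)\bigr),$$
which is at least $G(a,b,\lambda)$. The output mean of $Q_\lambda$ increases continuously from $-1$ to $1$, and it equals $\sigma a$ at $\lambda=0$. At the $\lambda$ where it equals $b$, the choice $K=Q_\lambda$ gives equality. ∎

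The function $e(m)$ is a finite supremum of affine functions of $m$, so it is convex and continuous on $[-1,1]$. It is even, with $e(0)=0$ and $e(1)=D(P\|Q)$.

Hence $\theta^*(R)$ is attained on the boundary of the convex hull of the compact planar curve $(c(m),e(m))$, and two values of $A$ suffice. Convexity also gives $e(m)<e(1)$ for $0\le m<1$. So $\theta^*(R)=D(P\|Q)$ exactly when $R\ge c(1)$, which is the table in Section 1.1.

Now let $U-X-Y$ be a Markov chain and put $A:=|\mathbb E[X|U]|$. Here $Q_{UXY}(u,x,y)=P_{UX}(u,x)\,Q(y|x)$ and $\mathbb E[Y|U]=\rho\,\mathbb E[X|U]$. Minimizing (2) separately for each value of $U$ gives
$$\mathsf{Han}(U)=\mathbb E\,e(A),\qquad\mathsf{IC}(U)=\mathbb E[\varphi(A)-\varphi(\rho A)].\tag{8}$$

In the next two subsections we fix an encoder $M$ of rate $R$, put $d:=\frac1nD(P_{M\mathbf Y}\|Q_{M\mathbf Y})$, and show that $d\le\theta^*(R)$.

### 4.2 The bound for $\sigma\ge0$

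Take $U$ from Theorem 1.2 and $A$ as in (8), so that $d\le\mathbb E\,e(A)$. If $\sigma>\rho$, then $\mathbb E\,c(A)=\mathsf{IC}(U)\le R$ and we are done.

If $0\le\sigma<\rho$, the hypothesis of Theorem 1.3 holds for the binary symmetric channel of correlation $\sqrt{\sigma/\rho}$. Lemma 3.4 therefore gives $d+\mathsf{IC}(U)\le R$. We may assume $d>0$. Let $A'$ equal $A$ with probability $d/\mathbb E\,e(A)$, independently of $A$, and let $A'=0$ otherwise. Then
$$\mathbb E\,e(A')=d\qquad\text{and}\qquad\mathbb E\,c(A')\le\mathsf{IC}(U)+d\le R.$$

### 4.3 The bound for $\sigma<0$

Here we must charge the full rate $I(U;X)$, so we recouple differently. We build a second string $\mathbf X'$ with the same message as $\mathbf X$, one coordinate at a time, in the manner of Marton's coupling [Mar86]. We first need a rearrangement inequality.

**Lemma 4.2.** *Let $\sigma<0\le\rho$. If $A$ and $A'$ are jointly distributed and have the same finitely supported law on $[-1,1]$, then $\mathbb E\,e(A',\rho A)\le\mathbb E\,e(A)$.*

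*Proof.* Write $G(a,b,\lambda)=\lambda b+a\psi(\lambda)-\chi(\lambda)$. The function $\psi(\lambda)=-\operatorname{artanh}(\sigma\tanh\lambda)$ is increasing.

Let $a\le a'$ and $b\le b'$. Given $\lambda_1,\lambda_2$, let $\lambda_-$ and $\lambda_+$ be their minimum and maximum. Then
$$G(a,b',\lambda_1)+G(a',b,\lambda_2)\le G(a,b,\lambda_-)+G(a',b',\lambda_+).$$
Maximizing over $\lambda_1,\lambda_2$ gives $e(a,b')+e(a',b)\le e(a,b)+e(a',b')$. That is, $e$ is supermodular.

Among all couplings of two given laws, the monotone one maximizes the expectation of a supermodular function [Lor53]. Since $\rho\ge0$, the monotone coupling here is $A'=A$. ∎

Let $m_i(\mu,x_{<i}):=\mathbb E[X_i\mid M=\mu,\,X_{<i}=x_{<i}]$. Draw $M$ from its law, and then draw triples $(X_i,X_i',Y_i)$ in order. Let $\mathcal F_i$ consist of $M$ and the first $i-1$ triples, and put
$$A_i:=m_i(M,X_{<i}),\qquad A_i':=m_i(M,X'_{<i}).$$
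Given $\mathcal F_i$, the $i$th triple is generated as follows.

1. Draw $X_i'$ with mean $A_i'$.
2. Draw $Y_i$ from $X_i'$ through a channel attaining $e(A_i',\rho A_i)$. Thus $Y_i$ has mean $\rho A_i$.
3. Draw $X_i=x$ with probability proportional to $p_{A_i}(x)\,P(Y_i|x)$.

Given $\mathcal F_i$, the pair $(X_i,Y_i)$ has law $p_{A_i}(x)P(y|x)$. So $(M,\mathbf X,\mathbf Y)$ has its original law under $P$. By step 1, $(M,\mathbf X')$ has the law of $(M,\mathbf X)$, which is the same under $P$ and $Q$.

We compare the law of $(M,\mathbf X',\mathbf Y)$ with $Q_{M\mathbf X\mathbf Y}$. Data processing gives
$$nd\le-H(\mathbf Y|M,\mathbf X')-\sum_i\mathbb E\log Q(Y_i|X_i').$$
Since conditioning reduces entropy, $H(\mathbf X',\mathbf Y|M)\ge\sum_iH(X_i',Y_i|\mathcal F_i)$. By step 1, $H(\mathbf X'|M)=\sum_iH(X_i'|\mathcal F_i)$. Subtracting, we get
$$H(\mathbf Y|M,\mathbf X')\ge\sum_iH(Y_i|X_i',\mathcal F_i).$$
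Step 2 and Lemma 4.2 now give
$$nd\le\sum_i\mathbb E\,e(A_i',\rho A_i)\le\sum_i\mathbb E\,e(A_i).$$
On the other hand,
$$\sum_i\mathbb E\,\varphi(A_i)=n\log2-H(\mathbf X|M)=H(M)\le nR.$$
Taking $A=|A_J|$ with $J$ uniform shows that $d\le\theta^*(R)$.

### 4.4 Matching tests

The following tests are instances of those in [Han87, SHA94]. It suffices to attain exponent $e(m)$ at rate $c(m)$ for each $m\in(0,1]$. The case $m=0$ is trivial. For a two-valued $A$, the players split the samples into two blocks and accept only if both blocks accept.

Let $k=\lfloor n(1-m)/2\rfloor$ and
$$N=\Bigl\lceil n2^n\Big/\binom nk\Bigr\rceil=e^{n\varphi(m)+o(n)}.$$
Choose independent uniform codewords $u^1,\ldots,u^N\in\{-1,1\}^n$. Give each an independent uniform label from a set of size $B=\lceil e^{nc(m)}\rceil$. Alice finds the first codeword $u^*$ at Hamming distance $k$ from $\mathbf X$. With probability at most $e^{-n}$ there is none, and she tells Bob to reject.

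Fix a small $\eta>0$. If $\sigma<\rho$, say that a word $u$ *passes* when $\langle u,\mathbf Y\rangle\ge n(\rho m-\eta)$. If $\sigma>\rho$, say that it passes when $\langle u,\mathbf Y\rangle\le n(\rho m+\eta)$.

Under $P$, the word $u^*$ passes with probability $1-o(1)$. Under $Q$, given $\mathbf X$ and $u^*$, the products $u_i^*Y_i$ are independent. They have mean $\sigma$ in $n-k$ coordinates and mean $-\sigma$ in the others. Apply the Chernoff bound with the maximizer $\lambda$ of $G(m,\rho m,\cdot)$, which has the sign of $\rho-\sigma$. It gives
$$Q[u^*\text{ passes}]\le e^{-n(e(m)-|\lambda|\eta)+O(1)}.\tag{9}$$

Call a codeword of another index a *rival* if it has the same label as $u^*$. The labels are independent of everything else, and each $u^l$ is independent of $\mathbf Y$. So under either source, for $0\le b\le1$,
$$\Pr[\text{some rival }u\text{ has }\langle u,\mathbf Y\rangle\ge nb]\le Ne^{-n\varphi(b)}/B.\tag{10}$$

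*Case $\sigma<0$.* Alice sends the index of $u^*$, and Bob accepts if $u^*$ passes. Inequality (9) bounds the error under $Q$.

*Case $0\le\sigma<\rho$.* Alice sends the label of $u^*$, and Bob accepts if some codeword with that label passes. Under $Q$, this adds to (9) the quantity (10) with $b=\rho m-\eta$. That quantity is $e^{-n(e(m)-O(\eta))+o(n)}$.

*Case $\sigma>\rho$.* Alice sends the label of $u^*$, and Bob accepts if every codeword with that label passes. Inequality (9) bounds the error under $Q$. Under $P$, by (10), some rival fails with probability at most $e^{n(\varphi(\rho m)-\varphi(\rho m+\eta))+o(n)}=o(1)$.

By Markov's inequality, some fixed choice of codewords and labels has both errors at most three times their averages. Letting $\eta\to0$ completes the proof of Theorem 1.4. ∎

## 5 Estimation with limited communication

In this section we use infinitesimal recouplings $w_i=1+\varepsilon h_i$. The hypothesis of Lemma 3.3 then says that $h_i$ is a martingale difference in both directions of time.

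All norms are $L^2$ norms under $P$. Let $S:=\sum_is(X_i,Y_i)$. The protocol does not vary with $t$, so the Fisher information of $(\Pi,\mathbf Y)$ is $\|\mathbb E[S\mid\Pi,\mathbf Y]\|^2$.

### 5.1 Fisher information at a given rate

**Lemma 5.1.** *For the protocol $U$ of Lemma 3.2, $\|\mathbb E[S\mid\Pi,\mathbf Y]\|^2\le n\,\mathsf{Fi}(U)$.*

*Proof.* Let $h_i$ be what remains of $s(X_i,Y_i)$ after subtracting its orthogonal projection onto the functions $a(U_i,X_i)+b(U_i,Y_i)$. By Lemma 3.1,
$$\mathbb E[h_i\mid\Pi,Z_0,\ldots,Z_{i-1}]=\mathbb E[h_i\mid\Pi,Z_i,\ldots,Z_n]=0.$$
So $h_i$ is orthogonal to every function of $(\Pi,\mathbf Y)$. It is also orthogonal to $h_j$ and to $s(X_j,Y_j)$ for $j\ne i$. Moreover $\mathbb E[h_i\,s(X_i,Y_i)]=\|h_i\|^2$. With $h=\sum_ih_i$, we obtain
$$\begin{aligned}\|\mathbb E[S\mid\Pi,\mathbf Y]\|^2&=\|\mathbb E[S-h\mid\Pi,\mathbf Y]\|^2\\&\le\|S-h\|^2\\&=\sum_i\bigl(\|s\|^2-\|h_i\|^2\bigr)=n\,\mathsf{Fi}(U).\qquad∎\end{aligned}$$

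*Proof of Theorem 1.5.* Lemmas 3.2 and 5.1 give the upper bound for every $n$.

For the lower bound, fix $U$. We may assume $\mathsf{IC}(U)<R$, by letting the first speaker abort with a small probability. The players simulate $n$ independent copies of $U$ using shared randomness, as in [BR14, LE18].

Consider the $j$th message, and let $I_j$ be its term in $\mathsf{IC}(U)$. For an $n$-tuple $u$ of $j$th messages, let $p(u)$ be its probability given the speaker's input and the earlier tuples. Let $q(u)$ be its probability given the listener's input and the earlier tuples. Put $\Lambda=\exp(nI_j+n^{2/3})$. The shared randomness assigns to each $u$, independently, a standard exponential variable $\xi_u$ and a uniform label from a set of size $\lceil n^2\Lambda\rceil$.

The speaker selects the tuple $u^*$ minimizing $\xi_u/p(u)$, which has law $p$, and sends its label. The listener looks for that label in the list $\{u\mid\xi_u\le n\Lambda q(u)\}$.

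We bound the failure probability in the ideal run, where all earlier tuples were delivered correctly. The real run agrees with the ideal one until the first failure.

- The minimum $\xi_{u^*}/p(u^*)$ is standard exponential, so it is at most $n$ with probability $1-o(1)$.
- The quantity $\log(p(u^*)/q(u^*))$ is a sum of $n$ independent bounded terms of mean $I_j$. So $p(u^*)\le\Lambda q(u^*)$ with probability $1-o(1)$.
- The list has expected size at most $n\Lambda$. So another member shares the label of $u^*$ with probability at most $1/n$.

Thus the simulation succeeds with probability $1-o(1)$, using $n\,\mathsf{IC}(U)+o(n)$ nats.

Let $a,b$ attain the minimum in (4). Let $T$ be the sum of $a(U,X)+b(U,Y)$ over the $n$ ideal copies. Then
$$\mathbb E\,T=0,\qquad\mathbb E[ST]=\mathbb E\,T^2=n\,\mathsf{Fi}(U),\qquad\mathbb E\,T^4=O(n^2).$$
Alice appends the empirical distribution of her pairs $(U,X)$ to the last message, which takes $O(\log n)$ nats. Bob can then compute $T$ whenever the simulation succeeds.

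Let $T'$ be his value, truncated to $[-L\sqrt n,L\sqrt n]$. Then $\|T'-T\|\le(O(1/L)+o(1))\sqrt n$. The Fisher information, averaged over the shared randomness, is at least
$$2\,\mathbb E[ST']-\mathbb E\,T'^2\ge n\bigl(\mathsf{Fi}(U)-O(1/L)-o(1)\bigr).$$
Fix a value of the shared randomness that does at least this well. Then let $n\to\infty$, followed by $L\to\infty$.

Finally, let $r=1$. Keep the posteriors $P_{X|U=u}$ fixed and vary their weights. Both $\mathsf{Fi}$ and $\mathsf{IC}$ are affine in the weights. Preserving $P_X$ and $\mathsf{IC}$ imposes $|\mathcal X|+1$ linear equations. A vertex of this polytope that maximizes $\mathsf{Fi}$ has at most $|\mathcal X|+1$ nonzero weights. ∎

### 5.2 Estimating a correlation

*Proof of Theorem 1.6.* The score is $s(x,y)=(xy-\rho)/(1-\rho^2)$. For a law $p$ on $\{-1,1\}^2$, put
$$\operatorname{res}(p):=\min_{a,b}\mathbb E_p\bigl(XY-a(X)-b(Y)\bigr)^2.$$
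This vanishes if $p$ has an empty cell. Otherwise the orthogonal complement of the functions $a(x)+b(y)$ is spanned by $xy/p(x,y)$, so $\operatorname{res}(p)=16\big/\sum_{x,y}p(x,y)^{-1}$. By (4),
$$\mathsf{Fi}(U)=\frac{1-\rho^2-\mathbb E\operatorname{res}(P_{XY|U})}{(1-\rho^2)^2}.\tag{11}$$

*Part 1.* With $A$ as in (8), we have $\operatorname{res}(P_{XY|U})=(1-A^2)(1-\rho^2)$. Hence $\mathsf{Fi}(U)=\mathbb E A^2/(1-\rho^2)$. The function
$$\varphi(m)-\varphi(\rho m)=\sum_{j\ge1}\frac{(1-\rho^{2j})\,m^{2j}}{2j(2j-1)}$$
is increasing and convex in $m^2$. By Jensen's inequality a constant $A$ is optimal, and a binary symmetric channel from $X$ to $U$ realizes it.

*Part 2.* Letting $m\to0$ in Part 1 shows that the constant cannot be lowered. To prove the bound, it suffices by Lemmas 3.2 and 5.1 to show that $\mathsf{Fi}(U)\le2\,\mathsf{IC}(U)/(1-\rho^2)^2$. By (11), this is the inequality $\mathbb E\,\Psi(P_{XY|U})\le\Psi(P)$ for
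$$\Psi(p):=2H_p(X|Y)+2H_p(Y|X)-\operatorname{res}(p).$$

We argue one message at a time, following [MI13]. A message of Alice splits the current posterior into posteriors with the same channel from $X$ to $Y$. A message of Bob does the same with the roles exchanged. As $\Psi$ is symmetric, it is enough to show that $\Psi$ is concave in $q=\Pr[X=1]$ when that channel is fixed.

If $Y$ is constant, then $\Psi=2H(X)$, which is concave. Otherwise (6) shows that $\alpha=\Pr[Y=1|X=1]$ and $\beta=\Pr[Y=1|X=-1]$ lie in $(0,1)$. Write $\bar z=1-z$, and put
$$y=q\alpha+\bar q\beta,\qquad w=q\alpha\bar\alpha+\bar q\beta\bar\beta,\qquad\kappa=\alpha\bar\alpha\beta\bar\beta.$$
Then $\operatorname{res}=16\kappa q\bar q/w$ and $y\bar y=w+q\bar q(\alpha-\beta)^2$. The entropy $H(Y|X)$ is linear in $q$, and differentiation gives
$$\frac{d^2}{dq^2}\operatorname{res}=-\frac{32\kappa^2}{w^3},\qquad\frac{d^2}{dq^2}H(X|Y)=-\frac1{q\bar q}+\frac{(\alpha-\beta)^2}{y\bar y}=-\frac{w}{q\bar q\,y\bar y}.$$
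So we need $16\kappa^2\,q\bar q\,y\bar y\le w^4$.

Let $s_3$ and $s_4$ be the third and fourth elementary symmetric polynomials of the four cells of $p$. Then $s_3=q\bar qw$ and $s_4=(q\bar q)^2\kappa$. The required inequality becomes
$$16s_4^2\,q\bar q\,y\bar y\le s_3^4.$$
If the rows of $p$ are $(p_1,p_2)$ and $(p_3,p_4)$, then $s_3=p_1p_2\,\bar q+p_3p_4\,q$. The AM–GM inequality gives $s_3^2\ge4s_4\,q\bar q$. Grouping by columns gives $s_3^2\ge4s_4\,y\bar y$. Multiplying the two finishes the proof. ∎

A $k$-bit protocol has $\mathsf{IC}(\Pi)\le k\ln2$ at every $\rho$, and shared randomness can be handled by conditioning on it. The van Trees inequality [GL95] then shows that every estimator, on every interval $\mathcal I\subset(-1,1)$ of length $2\delta$, satisfies
$$\sup_{\rho\in\mathcal I}\mathbb E_\rho(\hat\rho-\rho)^2\ge\Bigl(\sup_{\rho\in\mathcal I}\frac{2k\ln2}{(1-\rho^2)^2}+\frac{\pi^2}{\delta^2}\Bigr)^{-1}.$$
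When $\mathcal I$ shrinks to a point $\rho$ with $k\delta^2\to\infty$, the right-hand side is $(1-o(1))(1-\rho^2)^2/(2k\ln2)$.

## 6 Discussion

We bounded the divergence of a transcript by recoupling each step of a conditioned walk. This led to the exact exponent for all doubly symmetric binary sources and for the sources of Theorem 1.3. It also gave the optimal Fisher information for every positive finite source.

We have not determined $\theta(R)$ for arbitrary $P$ and $Q$. Theorem 1.2 alone is not always tight, and the three cases of Theorem 1.4 suggest that a general formula must decide which parts of a description can be hashed safely. We also do not treat the model in which both strings are compressed for a third party, or one-way estimation by an encoder that has no approximate knowledge of the parameter.

Our proofs concern finite alphabets. For Gaussian sources we expect a jointly Gaussian $U$ to be optimal in (4), which leads to the following.

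**Conjecture 6.1.** *For standard Gaussian variables with correlation parameter $\rho$, and for every $r\ge1$,*
$$\lim_{n\to\infty}\frac{F_r(n,R)}n=\frac{1+\rho^2}{(1-\rho^2)^2}\cdot\frac{1-e^{-2R}}{1+\rho^2e^{-2R}}.$$
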